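# MALA needs no warm start: square-root dimension dependence for the Langevin algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Metropolis-adjusted Langevin algorithm (MALA), with a fixed step size and the usual Gaussian initialization, mixes in $\tilde O(\kappa\sqrt d)$ steps. The target needs only a Lipschitz gradient and a log-Sobolev inequality. The rate is optimal up to logarithms. The best previous bound from this initialization was $\tilde O(\kappa d)$, even for strongly log-concave targets. By the same method, the Euler scheme has total variation error $\tilde O(h\sqrt d)$ per unit time, with no assumption on third derivatives and no convexity.

## 1. Introduction

Let $\pi\propto e^{-V}$ be a probability density on $\mathbb R^d$, and let $(S_t)$ be the semigroup of the diffusion $dX_t=-\nabla V(X_t)\,dt+\sqrt2\,dB_t$. Its Euler scheme, the unadjusted Langevin algorithm (ULA), has kernel
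$$Q(x,\cdot)=N(x-h\nabla V(x),\,2hI),$$
with density $q(x,y)$. MALA proposes $y\sim Q(x,\cdot)$ and accepts with probability $\min\{1,\pi(y)q(y,x)/(\pi(x)q(x,y))\}$. We write $P$ for its kernel. We use three hypotheses.

- **(S)** $V\in C^2$ and $-LI\preceq\nabla^2V\preceq LI$.
- **(LSI)** For some $\kappa\ge1$ and all smooth $f$, $\operatorname{Ent}_\pi(f^2)\le(2\kappa/L)\int|\nabla f|^2d\pi$.
- **(I)** The initial law is $\mu_0=\nu*N(0,I/(2L))$ for some probability measure $\nu$, and $\mu_0\le M\pi$. We put $D=d+\log M$.

If $V$ is strongly convex, (LSI) holds with $\kappa$ the condition number. If $V$ satisfies (S) and is strongly convex only outside a ball of fixed radius, (LSI) holds with $\kappa$ independent of $d$ [14].

Under (S) and (LSI), Gaussian initializations satisfy (I). We check in Section 8 that, for a global minimizer $x_*$ and an arbitrary point $x_0$, one can take
$$\begin{aligned}\mu_0&=N(x_*,I/L):&&\log M=\tfrac d2\log(e\kappa),\\ \mu_0&=N(x_0,I/(2L)):&&\log M=\tfrac d2\log(2e\kappa)+2(V(x_0)-\inf V).\end{aligned}\tag{1}$$
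The first is the standard *feasible start* [7]. Both are cold starts: $M$ is exponential in $d$.

### Previous results

Eberle and Majka [9] studied both chains for potentials that are not globally convex. They obtained dimension-free contraction rates for the Euler scheme. For a semi-implicit MALA their contraction requires $h=O(1/d)$, and they asked whether larger steps are possible.

For strongly convex $V$ satisfying (S), the works [7, 4, 11] led to the bound $\tilde O(\kappa d)$ for MALA from the feasible start. From a *warm* start, Chewi et al. [5] proved a $\sqrt d$ bound, which Wu, Schmidler and Chen [20] sharpened to the minimax rate $\tilde O(\kappa\sqrt d)$. Chewi et al. asked whether a similar bound holds from an explicit initialization.

Lee, Shen and Tian [12] then constructed initial laws with $M=e^{d}$ from which MALA needs $\tilde\Omega(\kappa d)$ steps. Since then the accepted picture has been a dichotomy: $d$ steps from a cold start and $\sqrt d$ from a warm one (see [1, 21]). Altschuler and Chewi [1] get around it by preparing a warm start with a different algorithm. Qin [17] proves a spectral gap $\tilde\Omega(1/(\kappa\sqrt d))$ for a randomized step size, but a spectral gap alone loses a factor $\log M$ in the mixing time.

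For ULA under (S), the standard total variation bounds are of order $d/\varepsilon^2$ [6, 8]. Under (LSI) the bound is $\tilde O(\kappa^2d/\varepsilon^2)$ [18]. Better rates, such as [13], assumed bounds on third derivatives, until Pedrotti and Whalley [16] obtained $\tilde O(\kappa\sqrt d/\varepsilon)$ in Wasserstein distance for strongly convex $V$.

### New results

Throughout, $c$ and $C$ denote positive universal constants.

**Theorem 1 (MALA from a cold start).** *Assume (S), (LSI) and (I). Let $\varepsilon\in(0,1)$ and $\ell=\log(e\kappa D/\varepsilon)$. If*
$$0<Lh\le\frac{c}{\ell\sqrt{D+\ell}},$$
*then $\|\mu_0P^n-\pi\|_{\rm TV}\le\varepsilon$ for all $n\ge15\kappa\ell/(Lh)$. In particular, from the feasible start MALA reaches accuracy $\varepsilon$ in*
$$O\big(\kappa\sqrt d\,\log^{5/2}(e\kappa d/\varepsilon)\big)\quad\text{steps}.$$

This answers the question of [5] affirmatively. The algorithm is unmodified: it is not lazy, the step size is fixed, and there is no preliminary phase. The traps constructed in [12] exist, but a chain started from a Gaussian is very unlikely to enter one.

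**Theorem 2 (Euler scheme in total variation).** *Assume (S) and (I). Let $0<Lh\le1$ and $\ell_h=\log(ed/(Lh))$. For every $n$,*
$$\|\mu_0Q^n-\mu_0S_{nh}\|_{\rm TV}\le C\,(1+nLh)\;Lh\sqrt{D+\ell_h}\;\ell_h.$$
*If (LSI) also holds, ULA reaches total variation accuracy $\varepsilon$ in $O(\kappa^2\sqrt{D+\ell}\,\ell^3/\varepsilon)$ steps.*

From the feasible start this improves $\tilde O(\kappa^2d/\varepsilon^2)$ to $\tilde O(\kappa^2\sqrt d/\varepsilon)$. The order $h\sqrt d$ is attained when $\mu_0=\pi=N(0,I)$, since then $\mu_0Q^n=N(0,(1+\Theta(h))I)$ for $nh\ge1$. We do not claim that the power of $\kappa$ in Theorem 2 is optimal. Theorem 1 is optimal in both $\kappa$ and $d$, by the following variant of the Gaussian lower bound in [12].

**Proposition 3.** *Let $\kappa\ge24$ and $d\ge C\log(\kappa d)$. There is a centered Gaussian target with $\kappa^{-1}I\preceq\nabla^2V\preceq I$ on which MALA started from $N(0,I)$, with any fixed step size, needs at least $c\kappa\sqrt{d/\log(\kappa d)}$ steps to reach total variation distance $1/4$.*

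These results concern the two classical algorithms. More elaborate samplers are now known to need fewer gradient queries [3, 15].

### Outline

Call a law *regular* if it is produced by about one unit of time of Euler or heat steps. The proof of Theorem 1 has four parts.

1. Regular laws give negligible mass to the set where the gradient is moderate but MALA tends to reject (Section 4).
2. The chain of accepted MALA moves is a perturbation of the Euler chain of size $\delta\approx h\sqrt d$ per step. After $k$ further steps, the effect of one perturbation decays roughly like $\delta/k$. The $1/h$ perturbations in a unit of time therefore have a small total effect (Lemma 8 and Proposition 9).
3. An iteration of Doeblin–Fortet type extends avoidance of the bad set to long times (Proposition 10).
4. Off the bad set, MALA nearly dominates a constant multiple of $S_h$, and so it inherits the entropy decay of the diffusion (Section 6).

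Comparing MALA with the diffusion is an idea used in [2, 5]. Section 3 gives discrete, second-order versions of the reverse Poincaré inequality [22] and of Driver-type integration by parts [19].

## 2. Conventions

By rescaling we take $L=1$. Write
$$g=\nabla V,\quad H=\nabla^2V,\quad Tx=x-hg(x),\quad J=I-hH,\quad\sigma=\sqrt{2h}.$$
Let $Z\sim N(0,I)$ and $\Gamma f(x)=e^{h\Delta}f(x)=\mathbb Ef(x+\sigma Z)$, so that $Qf=(\Gamma f)\circ T$. Kernels act componentwise on vector and matrix fields. We write $|\cdot|$ for the Euclidean and Hilbert–Schmidt norms, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_{\rm tr}$ for the trace norm. Constants in $O(\cdot)$ are universal.

In Sections 3–5 we fix a parameter $p$, set
$$r=D+p,\qquad\delta=h\sqrt r,\qquad\eta=e^{-p/8},$$
and assume
$$h\le1,\qquad p\ge32\log(ed/h),\qquad p\delta\le c_*,\tag{2}$$
where $c_*$ is a sufficiently small universal constant. In particular $h\le\delta\le c_*$. Let $m$ be the power of two with $1/8<mh\le1/4$.

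**Definition.** A law is *regular* if it equals $\nu K_1\cdots K_m$, where $\nu$ is any probability measure and each $K_i\in\{Q,\Gamma\}$.

The law $\mu_0$ in (I) is regular, because $m\sigma^2\le1/2$. So is $Q^m(x,\cdot)$ for every $x$. If $\mu$ is regular, then so is $\mu Q$.

We use the Gaussian Poincaré inequality and the Maurey–Pisier inequality [10]: for locally Lipschitz $f$ with $f(Z)$ integrable,
$$\mathbb Ee^{f(Z)-\mathbb Ef(Z)}\le\mathbb Ee^{2|\nabla f(Z)|^2}.\tag{3}$$

Suppose that a random vector $\Sigma$ satisfies $\mathbb Ee^{\langle u,\Sigma\rangle}\le e^{v|u|^2/2}$ for all $u$. Averaging over a Gaussian $u$ gives
$$\mathbb Ee^{|\Sigma|^2/(4v)}\le2^{d/2},\qquad\text{hence}\qquad\|\Sigma\|_{L^{2p}}\le C\sqrt{vr}.\tag{4}$$
This applies with $v=n$ to $\sum_{j\le n}A_jZ_j$, where the $Z_j$ are independent standard Gaussians and the $A_j$ are predictable with $\|A_j\|\le1$. It also applies with $v=1$ to $g$ under $\pi$, by integrating $e^{-V(x-u)}\ge e^{-V(x)+\langle u,g(x)\rangle-|u|^2/2}$. Setting
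$$G=2\sqrt r,\qquad\Omega=\{|g|\le G\},\qquad\Omega'=\{|g|\le G+1\},$$
we obtain
$$M\pi(\Omega^c)\le e^{-p},\qquad\mathbb P(|Z|>G)\le e^{-p}.\tag{5}$$

## 3. Regularity of the Euler chain

For a scalar or vector field $\phi$, let $\mathsf v(\phi)=(Q|\phi|^2-|Q\phi|^2)^{1/2}$. At each point this is a seminorm in $\phi$.

**Lemma 4 (test functions).** *Let $f$ be bounded and $1\le k\le m$. Put $w=\nabla Q^kf$, $\bar w=Qw$ and $\Phi=(Q^{k+1}f^2)^{1/2}$. Then, pointwise,*
$$|\bar w|^2\le Q|w|^2\le\frac{C\Phi^2}{kh},\qquad\mathsf v(w)\le\frac{C\Phi}{k\sqrt h},\qquad|\nabla\bar w|\le\frac{C\Phi}{kh}.$$

*Proof.* For bounded $\phi$ we have $\nabla Q\phi(x)=\sigma^{-1}J(x)\,\mathbb E[Z\phi(Tx+\sigma Z)]$. Bessel's inequality gives
$$\sigma|\nabla Q\phi|\le(1+h)\,\mathsf v(\phi).\tag{6}$$
Summing over components extends this to vector fields.

Let $u_j=Q^jf$ and $w_j=\nabla u_j$. For $j\ge1$ we have $w_{j+1}=JQw_j$. Since $(1+h)^m\le C$, it follows that for $0\le j<k$,
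$$|w_k|^2\le CQ^{k-j-1}|w_{j+1}|^2\le Ch^{-1}Q^{k-j-1}(Qu_j^2-u_{j+1}^2).$$
The sum over $j$ telescopes, and so
$$|\nabla Q^kf|^2\le C(kh)^{-1}Q^kf^2.\tag{7}$$
This proves the first claim. Combining (7) with the Poincaré inequality $\mathsf v(\phi)^2\le\sigma^2Q|\nabla\phi|^2$ gives, for bounded vector fields,
$$\mathsf v(Q^n\phi)^2\le C(n+1)^{-1}Q^{n+1}|\phi|^2\qquad(0\le n\le m).\tag{8}$$
The case $n=0$ is trivial.

Let $i=\lceil k/2\rceil$. Iterating $w_j=Qw_{j-1}-hHQw_{j-1}$ gives
$$w_k=Q^{k-i}w_i-h\sum_{j=i+1}^kQ^{k-j}(HQw_{j-1}).$$
Apply (8) and then (7) to each term:
$$\mathsf v(w_k)\le\frac{C\Phi}{\sqrt{kh}}\Big(k^{-1/2}+h\sum_{j=i+1}^k(k-j+1)^{-1/2}\Big)\le\frac{C\Phi}{k\sqrt h}.$$
The last step uses $kh\le1$. The third claim now follows from (6). ∎

**Lemma 5 (densities).** *Let $\mu$ be regular, and write $\mu$ also for its density. Then*
$$\big\|\nabla\mu/\mu\big\|_{L^p(\mu)}\le C\sqrt r,\qquad\big\|\,\|\nabla^2\mu/\mu\|_{\rm tr}\big\|_{L^p(\mu)}\le Crp.\tag{9}$$
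*Moreover, let $X\sim\mu$ be independent of $Z$, and let $Y_t=TX+t\sigma Z$ with $0<t\le1$. Then*
$$\big\|\,\|\mathbb E[ZZ^\top-I\mid Y_t]\|_{\rm tr}\big\|_{L^p}\le Chrp.\tag{10}$$

*Proof.* Realize $\mu$ as the law of $X_m$, where $X_{j+1}=T_jX_j+\sigma Z_{j+1}$ and $T_j\in\{T,\mathrm{id}\}$. Write $\nabla T_j(X_j)=J_j=I-hH_j$, so $\|H_j\|\le1$. Put $\Xi_{jk}=Z_jZ_k^\top-1_{j=k}I$ and $\mathbb E'=\mathbb E[\,\cdot\mid X_m]$. Differentiating the last Gaussian convolution shows that
$$\sigma\frac{\nabla\mu}{\mu}(X_m)=-\mathbb E'Z_m,\qquad\sigma^2\frac{\nabla^2\mu}{\mu}(X_m)=\mathbb E'\Xi_{mm}.$$

For $1\le j<m$, condition on all positions except $X_j$. The conditional density of $X_j$ is proportional to $\exp(-|Z_j|^2/2-|Z_{j+1}|^2/2)$. It is $C^1$, and its logarithmic gradient is $(J_jZ_{j+1}-Z_j)/\sigma$. The derivatives of $Z_j$ and $Z_{j+1}$ with respect to $X_j$ are $I/\sigma$ and $-J_j/\sigma$. Integrating by parts against $1$ and against $Z_k^\top$ gives
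$$\mathbb E'[Z_{j+1}-Z_j]=h\,\mathbb E'[H_jZ_{j+1}],\qquad\mathbb E'[\Xi_{j+1,k}-\Xi_{jk}]=h\,\mathbb E'[H_j\Xi_{j+1,k}].\tag{11}$$

For probability vectors $u,v$ on $\{1,\dots,m\}$, put $Z_u=\sum u_jZ_j$ and $\Xi_{u,v}=\sum u_jv_k\Xi_{jk}$. Given another probability vector $u'$, set
$$\lambda_j=\sum_{i>j}(u_i-u_i')\in[-1,1],\qquad\Sigma=\sum_{j=1}^{m-1}\lambda_jH_jZ_{j+1}.$$
Summation by parts in (11) yields
$$\mathbb E'[Z_u-Z_{u'}]=h\,\mathbb E'\Sigma,\qquad\mathbb E'[\Xi_{u,v}-\Xi_{u',v}]=h\,\mathbb E'\Big[\Sigma Z_v^\top-\sum_j\lambda_jv_{j+1}H_j\Big].\tag{12}$$

Let $[n]$ denote the uniform vector on the last $n$ indices. Take $u=[1]$ and $u'=[m]$ in the first identity. By (4),
$$\|\mathbb E'Z_m\|_{L^p}\le C\sqrt{r/m}+Ch\sqrt{mr}\le C\sqrt{hr}.$$
This is the first bound in (9).

Next take $u=[n]$, $u'=[2n]$ and $v\in\{[n],[2n]\}$. At most $2n$ of the $\lambda_j$ are nonzero, so $\|\Sigma\|_{L^{2p}}\le C\sqrt{nr}$. Also $\|Z_v\|_{L^{2p}}\le C\sqrt{r/n}$. The matrix in (12) has trace norm at most $h\,\mathbb E'[|\Sigma||Z_v|+d]$, which is $O(hr)$ in $L^p$. Since $\Xi_{u,v}^\top=\Xi_{v,u}$, we may change the two indices in turn. Thus $\mathbb E'[\Xi_{[n],[n]}-\Xi_{[2n],[2n]}]$ is $O(hr)$ in the same norm.

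So is $\Xi_{[m],[m]}$, whose trace norm is at most $|Z_{[m]}|^2+d/m$. Summing over the $\log_2m\le p$ dyadic scales gives
$$\big\|\,\|\mathbb E'\Xi_{mm}\|_{\rm tr}\big\|_{L^p}\le Chrp,\tag{13}$$
which completes (9).

For (10), take $X=X_m$, append $Y_t$ to the path, and integrate by parts in $X_m$. The logarithmic gradient is now $(t^{-1}J(X)Z-Z_m)/\sigma$. Testing against $Z^\top$ and $Z_m^\top$ gives
$$\mathbb E[J(X)(ZZ^\top-I)\mid Y_t]=t\,\mathbb E[Z_mZ^\top\mid Y_t],\qquad\mathbb E[J(X)ZZ_m^\top\mid Y_t]=t\,\mathbb E[\Xi_{mm}\mid Y_t].$$
Hence $\mathbb E[ZZ^\top-I\mid Y_t]$ differs from $t^2\,\mathbb E[\mathbb E'\Xi_{mm}\mid Y_t]$ by a matrix of trace norm at most $h\,\mathbb E[|Z|^2+d+|Z||Z_m|\mid Y_t]$. Now (10) follows from (13) and (4). ∎

## 4. Regular laws avoid the set of frequent rejection

MALA accepts the move $x\to y$ with probability $e^{-W(x,y)_+}$, where
$$W(x,y)=V(y)-V(x)-\tfrac12\langle y-x,g(x)+g(y)\rangle+\tfrac h4\big(|g(y)|^2-|g(x)|^2\big).$$
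The function $W$ is antisymmetric, and
$$\nabla_yW=\tfrac12(g(y)-g(x))-\tfrac12H(y)(y-x)+\tfrac h2H(y)g(y).\tag{14}$$
In particular,
$$|\nabla_xW|+|\nabla_yW|\le C(|y-x|+h|g(x)|).\tag{15}$$
Define
$$\overline W(x)=\mathbb EW(x,Tx+\sigma Z),\qquad\mathcal B=\Omega\cap\{\overline W>1/2\}.$$
At individual points $\overline W$ can be of order $hd$, which is the source of the lower bound in [12].

**Proposition 6.** *Every regular law $\mu$ satisfies $\mu(\mathcal B)\le e^{-p}$.*

*Proof.* We write $\overline W$ as an approximate double divergence and then integrate by parts against $\mu$.

Let $y=Tx+\sigma Z$. Gaussian integration by parts gives $\sigma\,\mathbb E\langle Z,g(y)\rangle=2h\Delta\Gamma V(Tx)$. Expanding $|g(y)|^2$ around $g(x)$, we find for $x\in\Omega'$ that
$$\overline W(x)=(\Gamma V-h\Delta\Gamma V)(Tx)-V(x)+h\langle g(x),\Gamma g(Tx)\rangle+O(\delta^2).$$
Here $V(Tx)=V(x)-h|g(x)|^2+O(\delta^2)$ and $\Gamma g(Tx)=\Gamma g(x)+O(\delta)$. Therefore, on $\Omega'$,
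$$\overline W=(\Gamma V-V-h\Delta\Gamma V)\circ T+h\langle g,\Gamma g-g\rangle+O(\delta^2).\tag{16}$$

Introduce the $C^1$ fields
$$F=\int_0^h(e^{t\Delta}g-\Gamma g)\,dt,\qquad\Theta_0=\int_0^he^{t\Delta}H\,dt,\qquad\Theta_1=-\int_0^ht\,e^{t\Delta}H\,dt.$$
By the heat equation,
$$\operatorname{div}F=\Gamma V-V-h\Delta\Gamma V,\qquad\operatorname{div}\Theta_0=\Gamma g-g,\qquad\operatorname{div}\Theta_1=F.$$
By (S),
$$|F|\le h\sigma\sqrt d,\qquad\|\nabla F\|\le2h,\qquad\|\Theta_0\|\le h,\qquad\|\Theta_1\|\le h^2.$$
It follows that $\operatorname{div}(F\circ T)=(\operatorname{div}F)\circ T+O(h^2d)$ and $\operatorname{div}(\Theta_0g)=\langle g,\Gamma g-g\rangle+O(hd)$. Put $U=F\circ T+h\Theta_0g$. Then, on $\Omega'$,
$$\overline W=\operatorname{div}U+O(\delta^2),\qquad U=\operatorname{div}\Theta_1+O(h\delta),\qquad|U|\le C\sqrt h\,\delta.\tag{17}$$

Let $\psi=(\min\{\overline W,\,G+1-|g|\})_+$ and $\varphi=\psi^{p-1}$. The function $\psi$ is bounded and vanishes outside $\Omega'$. By (15) it is Lipschitz, with $|\nabla\psi|\le C(1+\sqrt{hr})$. Since $\psi^p\le\overline W\varphi$, two integrations by parts give
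$$\begin{aligned}\int\psi^p\mu&\le C\delta^2\int\varphi\mu-\int\langle U,\nabla\varphi\rangle\mu-\int\varphi\langle U,\nabla\mu\rangle,\\-\int\varphi\langle U,\nabla\mu\rangle&\le Ch\delta\int\varphi|\nabla\mu|+\int\varphi\operatorname{tr}(\Theta_1\nabla^2\mu)+\int\langle\Theta_1\nabla\varphi,\nabla\mu\rangle.\end{aligned}$$
There are no boundary terms, because $\mu\in W^{2,1}$ and both $\varphi U$ and $\varphi\Theta_1$ are bounded and Lipschitz.

Put $s=\|\psi\|_{L^p(\mu)}$. Hölder's inequality, (9) and (17) give
$$s^p\le Cp\delta^2s^{p-1}+Cp(\sqrt h\,\delta+\delta^2)s^{p-2}.$$
By (2) both coefficients are small, so $s\le1/(2e)$. Since $\psi\ge1/2$ on $\mathcal B$, Markov's inequality finishes the proof. ∎

## 5. Perturbations of the Euler chain

Let $j(x,y)=q(x,y)e^{-W(x,y)_+}$ and $a(x)=\int j(x,y)\,dy>0$. The successive accepted states of MALA form a Markov chain with kernel $\hat P(x,dy)=j(x,y)\,dy/a(x)$.

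Let $\chi=\min\{1,(G+1-|g|)_+\}$, which equals $1$ on $\Omega$ and $0$ outside $\Omega'$. In this section $K$ denotes either of the two kernels
$$K=\chi K^\circ+(1-\chi)Q,\qquad K^\circ\in\{\hat P,S_h\}.$$
Its mean defect is $b(x)=\int y\,(K-Q)(x,dy)$. Let $\omega$ be Lebesgue measure on $(0,1]$ plus a unit mass at $1$.

**Lemma 7 (one step).** *Let $x\in\Omega'$ and $Y_t=Tx+t\sigma Z$. Let $\xi$ be the density of $K^\circ(x,\cdot)$ with respect to $Q(x,\cdot)$, evaluated at $Y_1$. For $1\le\lambda\le4p$,*
$$\mathbb Ee^{\lambda(W(x,Y_1)-\overline W(x))}\le e^{C\lambda^2\delta^2},\qquad\mathbb E\xi^\lambda\le e^{C\lambda^2\delta^2}.\tag{18}$$
*In particular $\mathbb E(\xi-1)^2\le C\delta^2$. For every $v\in\mathbb R^d$,*
$$\langle b(x),v\rangle^2\le Ch^2\delta^2|v|^2+Ch^3\int\mathbb E\langle H(Y_t)Z,v\rangle^2\,\omega(dt).\tag{19}$$

*Proof.* **The case $K^\circ=\hat P$.** By (15), the gradients of $W(x,Y_1)$ and $W(x,Y_1)_+$ with respect to $Z$ are at most $Ch(|Z|+\sqrt r)$. By Jensen's inequality, $\xi\le e^{-W_++\mathbb EW_+}$. Since $\lambda h$ is small, (3) gives both bounds in (18).

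Gaussian integration by parts gives
$$b(x)=\chi(x)\,\sigma\,\mathbb E[Z\xi]=-\chi(x)\,\sigma^2\,\mathbb E[\xi\,1_{W>0}\nabla_yW].$$
By (14),
$$\nabla_yW(x,Y_1)=\frac\sigma2\int_0^1H(Y_t)Z\,dt-\frac\sigma2H(Y_1)Z+O(\delta+h\sigma|Z|).$$
Cauchy–Schwarz now gives (19).

**The case $K^\circ=S_h$.** Let $\bar X_s=x-sg(x)+\sqrt2B_s$, so that $\bar X_h\sim Q(x,\cdot)$. Put
$$\mathcal N=-2^{-1/2}\int_0^h\langle g(\bar X_s)-g(x),dB_s\rangle.$$
Its quadratic variation satisfies $\langle\mathcal N\rangle\le h^3|g(x)|^2+2\int_0^h|B_s|^2ds$. Jensen's inequality in $s$ gives
$$\mathbb Ee^{2\lambda^2\langle\mathcal N\rangle}\le e^{C\lambda^2\delta^2}\,\mathbb Ee^{4\lambda^2h^2|Z|^2}\le e^{C'\lambda^2\delta^2}.$$
By Girsanov's theorem, $\xi$ is the conditional expectation of $e^{\mathcal N-\langle\mathcal N\rangle/2}$ given the endpoint. Jensen and Cauchy–Schwarz give $\mathbb E\xi^\lambda\le(\mathbb Ee^{2\lambda^2\langle\mathcal N\rangle})^{1/2}$, which proves (18).

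For the diffusion started at $x$, Gronwall's lemma gives $\mathbb E|g(X_s)|\le C\sqrt r$ for $s\le h$. Hence $\mathbb E|X_s-x-\sqrt2B_s|\le C\delta$, and
$$b(x)=-\chi(x)\int_0^h\mathbb E[g(X_s)-g(x)]\,ds=-\chi(x)\int_0^h(e^{s\Delta}g-g)(x)\,ds+O(h\delta).\tag{20}$$
Replacing $x$ by $Tx$ in the last integrand costs another $O(h\delta)$. Finally,
$$(e^{s\Delta}g-g)(Tx)=\sigma\int_0^{\sqrt{s/h}}\mathbb E[H(Y_t)Z]\,dt,$$
and (19) follows. ∎

Using only the gradient bound (7), the effect of one perturbation after $k$ steps would be bounded by $\delta/\sqrt k$. That is too large to sum over $k\le m$. The next lemma gives the improvement we need.

**Lemma 8 (decay of a perturbation).** *There are numbers $\theta_0,\dots,\theta_{m-1}$ with*
$$\sum_k\theta_k\le\theta:=C(\sqrt h+p\delta)\le1/4$$
*such that the following holds. For every regular $\mu$ there is a set $A_\mu$ with $4m\,\mu(A_\mu^c)^{1/2}\le\eta$ such that, for all bounded $f$ and $0\le k<m$,*
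$$\|1_{A_\mu}(K-Q)Q^kf\|_{L^2(\mu)}\le\theta_k\|f\|_{L^2(\mu Q^{k+1})}.$$

*Proof.* **The set $A_\mu$.** Let $X\sim\mu$ and $Y_t=TX+t\sigma Z$. Put $\Lambda=1+Chrp$, and define the events
$$E_t=\{\|\mathbb E[ZZ^\top\mid Y_t]\|>\Lambda\}\cup\{|Z|>G\}.$$
The conditional expectation is a ratio of Gaussian integrals, so it is jointly measurable in $t$ and $Y_t$. If the constant in $\Lambda$ is large enough, (10), Markov's inequality and (5) give $\mathbb P(E_t)\le2e^{-p}$. Define
$$A_\mu=\Big\{x:\int\mathbb E\big[|Z|^21_{E_t}\mid X=x\big]\,\omega(dt)\le1\Big\}.$$
Markov and Cauchy–Schwarz give $\mu(A_\mu^c)\le5de^{-p/2}$. By (2), this implies the stated bound on $\mu(A_\mu^c)$.

**Reduction to the mean defect.** Normalize $\|f\|_{L^2(\mu Q^{k+1})}=1$. For $k=0$, Lemma 7 allows $\theta_0=C\delta$. Let $k\ge1$, and use the notation of Lemma 4, so that $\mu(\Phi^2)=1$.

Subtract the linear function $y\mapsto\langle\bar w(x),y\rangle$ from $Q^kf$. By the Poincaré inequality, the remainder has standard deviation at most $\sigma\,\mathsf v(w)(x)$ under $Q(x,\cdot)$. Lemmas 7 and 4 therefore give, pointwise,
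$$|(K-Q)Q^kf-\langle b,\bar w\rangle|\le C\delta\sigma\,\mathsf v(w)\le C\delta\Phi/k.\tag{21}$$

**The mean defect.** Apply (19) with $v=\bar w(x)$, recalling that $b=0$ outside $\Omega'$. The first term has $\mu$-integral at most $Ch\delta^2/k\le C\delta^2/k^2$. For the second we must bound
$$\mathcal I=\int\mathbb E\big[1_{A_\mu}(X)\langle H(Y_t)Z,\bar w(X)\rangle^2\big]\,\omega(dt).$$
By the definition of $A_\mu$, the events $E_t$ contribute at most $\mu(|\bar w|^2)\le C/(kh)$.

On $E_t^c$ we replace $\bar w(X)$ by a function of $Y_t$. Let $Z'$ be an independent standard Gaussian, and put
$$\zeta_t=\mathbb E\big[w(Y_t+\sqrt{1-t^2}\,\sigma Z')\mid X,Z\big].$$
This depends only on $Y_t$. Given $X$, the argument of $w$ has law $Q(X,\cdot)$. So Jensen's inequality and Lemma 4 give
$$\mathbb E|\zeta_t|^2\le\frac C{kh},\qquad\mathbb E|\zeta_t-\bar w(X)|^2\le\mu(\mathsf v(w)^2)\le\frac C{k^2h}.$$
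Conditioning on $Y_t$ gives
$$\mathbb E[1_{E_t^c}\langle Z,H(Y_t)\zeta_t\rangle^2]\le\Lambda\,\mathbb E|\zeta_t|^2.$$
Since $|Z|^2\le4r$ on $E_t^c$, we also have
$$\mathbb E[1_{E_t^c}\langle H(Y_t)Z,\bar w(X)-\zeta_t\rangle^2]\le4r\,\mathbb E|\zeta_t-\bar w(X)|^2.$$
Altogether,
$$h^3\mathcal I\le C\Big(\frac{h^2\Lambda}k+\frac{h^2r}{k^2}\Big)\le C\Big((h+p\delta^2)\frac hk+\frac{\delta^2}{k^2}\Big).$$
We may therefore take
$$\theta_k=C\Big(\frac\delta{k+1}+(\sqrt h+\delta\sqrt p)\sqrt{\frac h{k+1}}\Big).$$
Since $mh\le1$ and $\log m\le p$, these numbers have the stated sum. ∎

**Proposition 9 (one unit of time).** *If $\mu$ is regular, $n\le m$ and $|f|\le1$, then*
$$\|(K^n-Q^n)f\|_{L^2(\mu)}\le2\theta\|f\|_{L^2(\mu Q^n)}+\eta.$$

*Proof.* Let $A_i$ be the set given by Lemma 8 for $\mu Q^i$. Define Markov kernels $K_i=1_{A_i}K+1_{A_i^c}Q$ and $\Pi_i=K_0\cdots K_{i-1}$, with $\Pi_0=I$. Then
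$$\Pi_n-Q^n=\sum_{i<n}\Pi_i(K_i-Q)Q^{n-1-i}.$$
Suppose that $\Pi_i:L^2(\mu Q^i)\to L^2(\mu)$ has norm at most $2$ for all $i<n$. By Lemma 8, $\Pi_n-Q^n$ has norm at most $2\theta$ from $L^2(\mu Q^n)$ to $L^2(\mu)$. Since $Q^n$ is a contraction between these spaces, $\Pi_n$ has norm at most $2$. By induction, both bounds hold for all $n\le m$.

Next,
$$K^n-\Pi_n=\sum_{i<n}\Pi_i(K-K_i)K^{n-1-i},$$
and $|(K-K_i)K^{n-1-i}f|\le2\cdot1_{A_i^c}$. Hence
$$\|(K^n-\Pi_n)f\|_{L^2(\mu)}\le4\sum_{i<n}\big(\mu Q^i(A_i^c)\big)^{1/2}\le\eta.\qquad∎$$

**Proposition 10 (all times).** *If $\mu$ is regular, then $\mu K^n(\mathcal B)\le(2n+4)\eta$ for all $n\ge0$.*

*Proof.* Let $\|f\|_*$ be the supremum of $\|f\|_{L^2(\mu')}$ over all regular $\mu'$. Define
$$f_0=1_{\mathcal B},\qquad f_{k+1}=|K^mf_k-Q^mf_k|.$$
Every $f_k$ takes values in $[0,1]$. Proposition 6 gives $\|f_0\|_*\le\eta$, and Proposition 9 gives $\|f_{k+1}\|_*\le\frac12\|f_k\|_*+\eta$. Thus $\|f_k\|_*\le2\eta$ for all $k$.

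Because $Q^m(x,\cdot)$ is regular for every $x$, we have the pointwise bound $Q^mf_k\le2\eta$. So $K^mf_k\le2\eta+f_{k+1}$, and by induction $K^{km}f_0\le2k\eta+f_k$.

Write $n=i+km$ with $0\le i<m$. One more application of Proposition 9 gives
$$\mu K^nf_0\le2k\eta+\mu K^if_k\le2k\eta+\tfrac32\|f_k\|_*+\eta\le(2k+4)\eta.\qquad∎$$

## 6. Proof of Theorem 1

Take $p=64(\ell+\log(1/h))$ and $N=\lceil15\kappa\ell/h\rceil$. Write $h=u/(\ell\sqrt{D+\ell})$ with $u\le c$. Then $p\le C\ell\log(1/u)$, so $p\delta\le Cu\log^{3/2}(1/u)$. Thus (2) holds if $c$ is small enough.

**Step 1: the chain stays in a good set.** Let $(X_n)$ be MALA started from $\mu_0$, and let $\tau$ be the first time it is outside $\mathcal G=\Omega\setminus\mathcal B$. Since $\mu_0P^n\le M\pi$, (5) gives $\mathbb P(X_n\notin\Omega)\le e^{-p}$.

Suppose that $\tau\le N$ and that $X_0,\dots,X_N\in\Omega$. Then the chain of accepted states reaches $\mathcal B$ within $N$ moves without leaving $\Omega$. On $\Omega$ its kernel agrees with $K=\chi\hat P+(1-\chi)Q$. By Proposition 10,
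$$\mathbb P(\tau\le N)\le(N+1)e^{-p}+\sum_{n\le N}\mu_0K^n(\mathcal B)\le CN^2\eta.\tag{22}$$

**Step 2: on the good set, MALA nearly dominates a multiple of $S_h$.** Let $s_h(x,y)$ be the density of $S_h$, and put $\beta=e^{-2}$. Fix $x\in\mathcal G$, so that $\overline W(x)\le1/2$. Apply (18) with $\lambda=4p$ and $K^\circ=S_h$. Markov's inequality gives
$$\mathbb P(W(x,Y_1)>1)\le e^{-p},\qquad\mathbb E[\xi1_{\xi>e}]\le e^{-p}.$$
For every Borel set $A$, therefore,
$$S_h(x,A)\le e^{-p}+e\,Q(x,A)\le(1+e)e^{-p}+e^2\int_Aj(x,y)\,dy.$$
Taking $A=\{y:\beta s_h(x,y)>j(x,y)\}$ gives $\int(\beta s_h-j)_+\,dy\le e^{-p}$. Equivalently,
$$\int(j-\beta s_h)_+\,dy\le a(x)-\beta+e^{-p}.\tag{23}$$

**Step 3: an auxiliary kernel that contracts entropy.** Define
$$\rho(x,y)=(1-2e^{-p})\,1_{\mathcal G}(x)1_{\mathcal G}(y)\,\big(j(x,y)-\beta s_h(x,y)\big)_+.$$
By (23), $\int\rho(x,y)\,dy\le1-\beta$ for every $x$. Both $P$ and $S_h$ are reversible, so $\pi(x)\rho(x,y)$ is symmetric almost everywhere. Hence
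$$(1-\beta)R(x,dy)=\rho(x,y)\,dy+\Big(1-\beta-\int\rho(x,z)\,dz\Big)\delta_x(dy)$$
defines a $\pi$-reversible Markov kernel $R$. Put $\tilde P=\beta S_h+(1-\beta)R$.

Under (LSI), $\mathrm{KL}(\mu S_h\|\pi)\le e^{-2h/\kappa}\mathrm{KL}(\mu\|\pi)$ [22, Theorem 5.2.1]. The kernel $R$ does not increase relative entropy. By convexity,
$$\mathrm{KL}(\mu\tilde P\|\pi)\le(1-\beta h/\kappa)\,\mathrm{KL}(\mu\|\pi).$$
Since $\mathrm{KL}(\mu_0\|\pi)\le D$ and $\beta hN/\kappa\ge2\ell$, Pinsker's inequality gives
$$\|\mu_0\tilde P^N-\pi\|_{\rm TV}\le\varepsilon/2.\tag{24}$$

**Step 4: comparison.** For $x,y\in\mathcal G$ we have $j\le\beta s_h+\rho+2e^{-p}j$. By (23), the holding probabilities satisfy
$$1-a(x)\le1-\beta-\int\rho(x,y)\,dy+e^{-p}.$$
Hence $1_{\mathcal G}P(1_{\mathcal G}f)\le\tilde Pf+3e^{-p}$ for every $f$ with values in $[0,1]$. Iterating this inequality gives, for all $A$,
$$\mathbb P(X_N\in A,\ \tau>N)\le\mu_0\tilde P^N(A)+3Ne^{-p}.$$
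With (22) and (24), we conclude that
$$\|\mu_0P^N-\pi\|_{\rm TV}\le\varepsilon/2+CN^2\eta.$$
Here $N\le Ce^{2\ell}/h$ and $\eta=e^{-8\ell}h^8$, so the last term is at most $\varepsilon/2$. Since the distance to $\pi$ is nonincreasing in $n$, the first assertion follows. For the feasible start, (1) gives $D+\ell\le Cd\ell$ and $\ell\le C\log(e\kappa d/\varepsilon)$, which gives the second. ∎

## 7. Proof of Theorem 2

Take $p=32\ell_h$. If $p\delta>c_*$, the claimed bound is trivial, so assume (2). Let $K=\chi S_h+(1-\chi)Q$. We first show that
$$\|\mu K^n-\mu Q^n\|_{\rm TV}\le Cp\delta\qquad\text{for regular }\mu\text{ and }n\le m.\tag{25}$$

Let $0\le f\le1$ and $\phi_k=(K-Q)Q^kf$, so that $|\phi_k|\le1$ and
$$\mu(K^n-Q^n)f=\sum_{k<n}\mu K^{n-1-k}\phi_k.$$
Lemma 8 gives $\|\phi_k\|_*\le\theta_k+\eta$. By Proposition 9, replacing each $K^{n-1-k}$ by $Q^{n-1-k}$ changes the sum by at most $2\theta^2+2m\eta\le Cp\delta$. To prove (25), it therefore suffices to show that
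$$|\mu'(\phi_k)|\le C\delta/(k+1)\qquad\text{for every regular }\mu'.$$

For $k=0$ this follows from Lemma 7. For $k\ge1$, put $\Theta_2=\int_0^h(h-t)e^{t\Delta}H\,dt$. Then $\|\Theta_2\|\le h^2$, and (20) says that $b=-\chi\operatorname{div}\Theta_2+O(h\delta)$. By (21) and Lemma 4, with $\Phi\le1$,
$$\phi_k=-\chi\langle\operatorname{div}\Theta_2,\bar w\rangle+O(\delta/k).$$
Integrate by parts, and use $|\nabla\chi|\le1$, Lemma 4 and (9):
$$\Big|\int\chi\langle\operatorname{div}\Theta_2,\bar w\rangle\mu'\Big|\le h^2\int\Big(\sqrt d\,|\nabla\bar w|+|\bar w|+|\bar w|\frac{|\nabla\mu'|}{\mu'}\Big)\mu'\le\frac{Ch^2\sqrt r}{kh}=\frac{C\delta}k.$$
This proves (25).

For general $n$, telescope over at most $1+8nh$ blocks of length at most $m$. Each term has the form $\mu_0Q^i(K^k-Q^k)K^{n-i-k}$ with $k\le m$, and $\mu_0Q^i$ is regular. Thus
$$\|\mu_0K^n-\mu_0Q^n\|_{\rm TV}\le C(1+nh)p\delta.$$
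The chains with kernels $K$ and $S_h$ can be coupled to agree until they leave $\Omega$. Since $\mu_0S_t\le M\pi$, (5) gives $\|\mu_0K^n-\mu_0S_{nh}\|_{\rm TV}\le ne^{-p}\le nh\delta$. This proves the first assertion.

Under (LSI), take $h=c\varepsilon/(\kappa\ell^2\sqrt{D+\ell})$ and $n=\lceil\kappa\ell/h\rceil$. For small $c$, the bound just proved is at most $\varepsilon/2$. Entropy decay and Pinsker's inequality give $\|\mu_0S_{nh}-\pi\|_{\rm TV}\le\varepsilon/2$. ∎

## 8. The initialization and the lower bound

**Proof of (1).** Let $\gamma_s$ be the density of $N(0,sI)$. Hypothesis (LSI) implies a Poincaré inequality, so $\operatorname{Cov}(\pi)\preceq\kappa I$. Gaussians maximize entropy for a given covariance. The differential entropy of $\pi$ is therefore at most $-\log\gamma_{e\kappa}(0)$, and hence $\sup\pi\ge\gamma_{e\kappa}(0)$.

By (S), $\pi(x_*+v)\ge(\sup\pi)e^{-|v|^2/2}$. This gives the first line of (1). Also by (S), $|g(x_0)|^2\le2(V(x_0)-\inf V)$, and so
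$$V(x_0+v)\le V(x_0)+\tfrac12|g(x_0)|^2+|v|^2\le\inf V+2(V(x_0)-\inf V)+|v|^2.$$
Comparing with $\gamma_{1/2}(v)$ gives the second line. ∎

**Proof of Proposition 3.** Let $V(x)=\frac12\sum\lambda_ix_i^2$, with $\lambda_1=1/\kappa$ and $\lambda_i=1/2$ for $i\ge2$. Then
$$W(x,y)=\frac h4\sum_i\lambda_i^2(y_i^2-x_i^2).$$
The event $\{x_1^2\ge\kappa/4\}$ has probability greater than $0.6$ under $\pi$ and less than $0.02$ under $N(0,I)$. Total variation distance at most $1/4$ at time $n$ therefore requires $\mathbb P(X_{n,1}^2\ge\kappa/4)\ge1/3$. Let $h_1=C_1\sqrt{\log(\kappa d)/d}$ with $C_1$ a large constant. By hypothesis we may assume $h_1\le1$.

*Suppose $h\le h_1$.* Given the current state and the other proposed coordinates, the acceptance probability is nonincreasing in $y_1^2$. It is therefore nonpositively correlated with $y_1^2-x_1^2$, whose mean is at most $2h$. Hence $\mathbb EX_{n,1}^2\le1+2hn$. This must be at least $\kappa/12$, so $n\ge\kappa/(48h_1)$.

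*Suppose $h>h_1$.* Let $x\sim N(0,I)$ and $y\sim Q(x,\cdot)$. The variables $y_i^2-x_i^2=(y_i-x_i)(y_i+x_i)$ are independent, with subexponential norm at most $C(1+h)\sqrt{h+h^2}$. Their means are nonnegative, and equal $h+h^2/4$ for $i\ge2$. Bernstein's inequality gives
$$\mathbb P(W\le ch^2d)\le2e^{-cd\min(h,1)}.$$
So $\mathbb Ea(X_0)\le3e^{-cdh_1^2}\le(\kappa d)^{-2}$. The chain has moved by time $n$ with probability at most $n(\kappa d)^{-2}$, which forces $n\ge c(\kappa d)^2$. ∎
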